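\documentclass[11pt]{article}
\usepackage[total={7in, 8in}]{geometry}
\usepackage{amsmath,amsthm,amssymb,cite}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Twinkling Exponents for Random Phase Screens on $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
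\begin{document}
\maketitle

\begin{abstract}
A short wave that has crossed a smooth random screen is focused onto caustics, and the moments of its intensity grow like powers of the wavenumber. These powers are the twinkling exponents, introduced by M.~V.~Berry in 1977. Berry obtained them heuristically from a competition among the singularities of the phase. For screens of dimension two or more, that computation requires a classification of singularities and so reaches only moments of low order. We determine the twinkling exponents of Gaussian screens for every integer moment and in every dimension. They are given by a closed formula, and the competition is always won by a sum of $k$th and $(k+1)$st powers. The lower bound adapts E.~Randles's treatment of oscillatory integrals by anisotropic dilations. For the upper bound, we apply dilations to phases with formal power series coefficients, and we show that whatever degeneracy no dilation can remove is too rare to affect the moments.
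\end{abstract}

\noindent{\small\bf Keywords:} Oscillatory Integrals, Random Caustics, Log Canonical Thresholds\\

\noindent{\small\bf Mathematics Subject Classification:} Primary 42B20; Secondary 60G60, 14B05 \& 78A45

\section{Introduction}

Let $S$ be a centered, stationary, real Gaussian field on $\R^d$. We assume throughout that its spectral measure $\rho$ has finite moments of all orders, so that $S$ is smooth, and that the support of $\rho$ has non-empty interior. The field with covariance $e^{-|x-y|^2}$ is an example. Fix a real-valued $\phi\in C^\infty(\R^d)$ and a non-zero $\chi\in C_c^\infty(\R^d)$, and put
\begin{equation*}
\psi_\lambda=\lambda^{d/2}\int_{\R^d}e^{i\lambda(S(x)+\phi(x))}\chi(x)\,dx .
\end{equation*}
For $\phi(x)=|x|^2/2$, this is the Fresnel approximation to a wave of wavenumber $\lambda$ observed behind the screen $S$, a standard model for starlight crossing the atmosphere. We study the intensity moments $\E|\psi_\lambda|^{2s}$ as $\lambda\to\infty$.\\

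\noindent If the critical points of $S+\phi$ are non-degenerate, then $\psi_\lambda$ stays bounded. The higher moments are nevertheless governed by the rare screens that put the observer near a caustic. Berry \cite{Berry77} argued that they grow like $\lambda^{\nu_s}$ for universal numbers $\nu_s$, the \textbf{twinkling exponents}; see also \cite{BU80}. Suppose that a given type of critical point makes $|\psi_\lambda|$ as large as $\lambda^{d/2-\mu}$ and does so with probability $\lambda^{-\gamma}$. It then contributes the exponent $sd-2s\mu-\gamma$, and $\nu_s$ should be the largest of these numbers. When $d=1$, the only competitors are the germs $x^k$, and Berry found all the exponents; J.~H.~Hannay \cite{Han82} analyzed this case directly through the moment integrals. When $d=2$, Berry ran the competition over V.~I.~Arnold's lists of singularities for $s\leq 13$.

There are two obstacles to going further. Singularities in two or more variables have no complete classification, and most of them are not weighted homogeneous \cite{AGV88}. Also, the decay rate of an oscillatory integral can be made worse by a small perturbation of the phase \cite{Var76}, so the competition does not by itself bound a moment from above. To our knowledge, the full sequence of exponents has not been determined for any $d\geq2$.\\

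\noindent To state our result, write $t_+=\max\{t,0\}$ and, for $k\geq 2$ and $1\leq i\leq d$, set
\begin{equation*}
K(n,k)=\binom{n+k-1}{n}\qquad\mbox{and}\qquad p_{k,i}=K(d+1,k)+d+2-2i .
\end{equation*}

\begin{theorem}\label{thm:Main}
Let $d\geq1$ and $s\geq2$ be integers, and define
\begin{equation}\label{eq:Nu}
\nu_s(d)=\sum_{k=2}^\infty\sum_{i=1}^d\frac{(2s-p_{k,i})_+}{k(k+1)} .
\end{equation}
For each $\delta>0$, there are positive constants $C$ and $C'$ such that
\begin{equation*}
C\lambda^{\nu_s(d)}\leq \E|\psi_\lambda|^{2s}\leq C'\lambda^{\nu_s(d)+\delta}
\end{equation*}
for all sufficiently large $\lambda$.
\end{theorem}

\noindent The sum in \eqref{eq:Nu} has finitely many non-zero terms. The lower bound is produced by one of the germs
\begin{equation}\label{eq:Germs}
Q_{k,c}(x)=x_1^k+\cdots+x_c^k+x_{c+1}^{k+1}+\cdots+x_d^{k+1},
\end{equation}
and the lead passes from $Q_{k,c}$ to $Q_{k,c-1}$ when $2s$ crosses $p_{k,c}$.

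\begin{example}\label{ex:Table}
The first exponents are as follows. The row $d=2$ is the case of a physical screen.
\begin{equation*}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccccccc}
s&2&3&4&5&6&7&8&9&10&11&12&13\\\hline
d=1&0&\frac13&\frac34&\frac54&\frac95&\frac{12}5&3&\frac{11}3&\frac{13}3&5&\frac{40}7&\frac{45}7\\
d=2&0&\frac13&1&\frac53&\frac52&\frac72&\frac92&\frac{11}2&\frac{13}2&\frac{38}5&\frac{44}5&10\\
d=3&0&\frac13&1&2&3&4&\frac{31}6&\frac{13}2&8&\frac{19}2&11&\frac{25}2
\end{array}
\end{equation*}
\end{example}

\noindent Our lower bound draws on the work of Randles on convolution powers \cite{Ran22}. There, a degenerate oscillatory integral is rescaled by a one-parameter group $t^E$. Its size is read off from the homogeneous order $\tr E$, its limit is an oscillatory \emph{attractor}, and its tail is controlled by oscillation in a single radial variable. This rescaling gives the lower bound almost directly. For the upper bound, the phase is arbitrary and no group is given in advance. We first use a radial estimate to pass to a problem about homogeneous forms. We then work over the ring $\C[[z]]$, where a suitable dilation can be constructed for every phase: we rescale for as long as the points carrying the integral lie in a hyperplane. The main step is to show that the phases at which this process stops form a small family.

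The closest rigorous work known to us concerns Tarry's problem \cite{AKC79,BGZZ21}, which asks when a moment of an oscillatory integral converges as the phase ranges over polynomials of a fixed degree. Here the degree is unrestricted and the question is the exact rate of divergence. Our use of o-minimality extends the stationary set estimate of S.~Basu, S.~Guo, R.~Zhang and P.~Zorin-Kranich \cite{BGZZ21}. The stopping rule for the dilations is an algebraic relative of the broad--narrow dichotomy of \cite{BG11}. We rely on M.~Musta\c{t}\u{a}'s description of log canonical thresholds by jets \cite{Mus02}. For earlier uses of exponential sums or their cohomology to bound dimensions, see \cite{BS20,Gla24}, and for the singularities of convolutions of polynomial maps, see \cite{GH19}.\\

\noindent Section \ref{sec:Attractors} proves the lower bound. Section \ref{sec:Formal} introduces formal oscillatory integrals and constructs the dilations. Section \ref{sec:Forms} contains the main step, Proposition \ref{prop:Forms}. In Section \ref{sec:Moments}, we optimize over dilations and prove the upper bound. Examples and questions follow in Sections \ref{sec:Examples} and \ref{sec:Discussion}. The appendix states the standard facts (L1)--(L4) on thresholds and (E1)--(E5) on exponential cohomology that we use, and proves one elementary inequality.\\

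\noindent\textbf{Notation:} We write $V_k$ for the complex polynomials of degree at most $k$ in $d$ variables and $\cH_{n,k}$ for the complex forms of degree $k$ in $n$ variables. For a non-increasing vector $b$ with non-negative entries, put
\begin{equation*}
|b|=\sum_ib_i\qquad\mbox{and}\qquad h(b)=\sum_{i<j}(b_i-b_j).
\end{equation*}
Each coordinate $\beta_i$ sums to $K(n,k)$ over $\{\beta\in\N^n:|\beta|=k\}$, and to $K(d+1,k)$ over $\{\beta\in\N^d:|\beta|\leq k\}$. Also, $K(n,k)=K(n,k-1)+K(n-1,k)$. The dimension of a subset of a complex variety is the dimension of its Zariski closure.

\section{The Attractors}\label{sec:Attractors}

For $k\geq2$ and $0\leq c\leq d$, let $b=b^{k,c}$ have its first $c$ entries equal to $1/k$ and the rest equal to $1/(k+1)$. With $E=\diag(b)$, we have $Q_{k,c}(t^Ex)=tQ_{k,c}(x)$ and $\tr E=|b|$. Define
\begin{equation}\label{eq:Lambda}
\Lambda_{k,c}(p)=(p-1)|b|-h(b)+\sum_{\beta\neq0}(1-b\cdot\beta)_+=\dim V_k-1+\sum_{i=1}^d(p-p_{k,i})b_i .
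\end{equation}
The second equality holds because $b\cdot\beta\leq1$ for $|\beta|\leq k$ and $b\cdot\beta\geq1$ for $|\beta|>k$. Put $\Lambda=\min_{k,c}\Lambda_{k,c}$.

\begin{lemma}\label{lem:Lambda}
We have $\Lambda(2s)=sd-\nu_s(d)$. The function $\Lambda$ is affine between consecutive numbers $p_{k,c}$, and $\Lambda(p_{k,c})=\Lambda_{k,c}(p_{k,c})$ for $1\leq c\leq d$.
\end{lemma}
\begin{proof}
By \eqref{eq:Lambda},
\begin{equation*}
\Lambda_{2,d}(p)=\frac{pd}2,\qquad \Lambda_{k,c-1}(p)=\Lambda_{k,c}(p)-\frac{p-p_{k,c}}{k(k+1)},\qquad \Lambda_{k,0}=\Lambda_{k+1,d}.
\end{equation*}
The sequence $p_{2,d},\dots,p_{2,1},p_{3,d},\dots,p_{3,1},\dots$ is increasing, since $p_{k+1,d}-p_{k,1}=\binom{d+k}{d}-2d+2>0$. The minimum is therefore reached by taking exactly those steps for which $p>p_{k,c}$.
\end{proof}

\noindent Write $Q=Q_{k,c}$. In the language of \cite{Ran22}, the value of its attractor at the origin is, up to normalization,
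\begin{equation*}
H_Q=\Big(\int_\R e^{iy^k}dy\Big)^c\Big(\int_\R e^{iy^{k+1}}dy\Big)^{d-c}.
\end{equation*}
This is non-zero, since $\int e^{iy^j}dy$ has real part $2\Gamma(1+1/j)\cos(\pi/2j)$. Fix a product $\omega$ of one-dimensional smooth cutoff functions, equal to $1$ near $0$. We denote the Taylor coefficients of a function $G$ at $0$ by $G_\beta$.

\begin{lemma}\label{lem:LocalLimit}
Let $\mathcal B$ be a bounded subset of $C^\infty(\{|x|\leq1\})$ and let $\epsilon>0$. There are $\delta,\eta>0$, which may be taken arbitrarily small, such that the following holds for all large $\lambda$. If $f,G\in\mathcal B$, $G$ is real, and
\begin{equation}\label{eq:Close}
|G_\beta-Q_\beta|\leq\eta\lambda^{-(1-b\cdot\beta)_+}\qquad(1\leq|\beta|\leq k+1),
\end{equation}
then
\begin{equation*}
\Big|\lambda^{|b|}\int e^{i\lambda(G(x)-G(0))}f(x)\omega(\delta^{-E}x)\,dx-f(0)H_Q\Big|\leq\epsilon .
\end{equation*}
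\end{lemma}
\begin{proof}
Assume $G(0)=0$. For $1\leq r\leq\delta\lambda$, Taylor's theorem and \eqref{eq:Close} give
\begin{equation}\label{eq:Shell}
\lambda G((r/\lambda)^Ey)=r\Big(Q(y)+O\big(\eta+(r/\lambda)^{1/(k+1)}\big)\Big)
\end{equation}
in every $C^M$ norm on the support of $\omega$. For $1\leq T\leq\delta\lambda$, write
\begin{equation*}
\omega(\delta^{-E}x)=\omega((\lambda/T)^Ex)+\int_T^{\delta\lambda}\omega_1((\lambda/r)^Ex)\,\frac{dr}r,\qquad \omega_1(y)=-Ey\cdot\nabla\omega(y).
\end{equation*}
The gradient of $Q$ does not vanish on the support of $\omega_1$. If $\delta$ and $\eta$ are small, the substitution $x=(r/\lambda)^Ey$ and repeated integration by parts bound the contribution of the second term by $C\int_T^\infty r^{|b|-d-1}dr/r\leq C/T$. By \eqref{eq:Shell} with $r=T$, the first term contributes
\begin{equation*}
f(0)\int e^{iQ(y)}\omega(T^{-E}y)\,dy+O_T(\eta)+o(1)
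\end{equation*}
as $\lambda\to\infty$. The last integral tends to $H_Q$ as $T\to\infty$. Choose $T$ large and then $\eta$ small.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:Main}]
Since $2s\geq4=p_{2,d}$, we can choose $k$ and $c<d$ with $\Lambda(2s)=\Lambda_{k,c}(2s)$. Then $|b|<d/2$. After a translation, $\chi(0)\neq0$.

A non-zero exponential polynomial cannot vanish on the support of $\rho$. Hence any finite collection of distinct derivatives of $S$, taken at one or several points, is a non-degenerate Gaussian vector. Let $J$ be the vector of Taylor coefficients of $S+\phi$ at $0$ of order at most $k+1$. Gaussian regression gives
\begin{equation*}
S+\phi=F(J,\cdot),\qquad F(J,x)=\sum_\beta J_\beta f_\beta(x)+S'(x),
\end{equation*}
where the $f_\beta$ are deterministic and smooth, and $S'$ is a smooth Gaussian field independent of $J$. For every value of $J$, the Taylor coefficients of $F(J,\cdot)$ up to order $k+1$ are the $J_\beta$. The vector $\nabla S'(x)$ is non-degenerate for $x\neq0$. By Bulinskaya's lemma \cite[Proposition 6.5]{AW09}, almost surely all critical points of $F(Q,\cdot)$ other than $0$ are non-degenerate. Fix such an $S'$.

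For $\tau\in\R^d$ and a matrix $A=(A_{il})_{i\leq c<l}$, let $g_A$ be the shear replacing $x_i$ by $x_i+\sum_{l>c}A_{il}x_l$ for $i\leq c$, and put $G(x)=F(J,\tau+g_Ax)$. Let $\mathcal A_0$ be the set of exponents of the monomials $x_i^{k-1}$, $x_l^k$ and $x_i^{k-1}x_l$, where $i\leq c<l$. At $(J,\tau,A)=(Q,0,0)$, the derivative of $(G_\beta)_{\beta\in\mathcal A_0}$ with respect to $(\tau,A)$ is diagonal and invertible. So there are smooth functions $\tau(J)$ and $A(J)$ that make these coefficients vanish. Then $\tau$, $A$ and the $G_\beta$ with $\beta\notin\mathcal A_0$ and $|\beta|\leq k+1$ form a system of coordinates for $J$ near $Q$.

Let $\Omega_\lambda$ be the set of $J$ near $Q$ for which $|\tau|,|A|,|G(0)|\leq\eta$ and \eqref{eq:Close} holds. Since the sum of $1-b\cdot\beta$ over $\mathcal A_0$ is $|b|+h(b)$, the probability that $J\in\Omega_\lambda$ is at least a constant times $\lambda^{-\gamma}$, where
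\begin{equation*}
\gamma=\sum_{\beta\neq0}(1-b\cdot\beta)_+-|b|-h(b).
\end{equation*}
Apply Lemma \ref{lem:LocalLimit} with $f(x)=\chi(\tau+g_Ax)$ and $\epsilon=|\chi(0)H_Q|/4$. If $\eta$ is small enough in terms of $\delta$, the critical points of $G$ on the support of $f\cdot(1-\omega(\delta^{-E}\cdot))$ are uniformly non-degenerate. That part of the integral is thus $O(\lambda^{-d/2})=o(\lambda^{-|b|})$. Consequently, $|\psi_\lambda|$ is at least a constant times $\lambda^{d/2-|b|}$ on $\Omega_\lambda$. As $sd-2s|b|-\gamma=\nu_s(d)$, we obtain
\begin{equation*}
\liminf_{\lambda\to\infty}\lambda^{-\nu_s(d)}\,\E\big(|\psi_\lambda|^{2s}\,\big|\,S'\big)>0
\end{equation*}
almost surely. Fatou's lemma finishes the proof.
\end{proof}

\section{Formal Oscillatory Integrals}\label{sec:Formal}

Let $U$ be a finite-dimensional space of polynomials on $\C^n$. For $\bx,\by\in(\C^n)^s$, define $\Psi_U(\bx,\by)\in U^*$ by
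\begin{equation*}
\Psi_U(\bx,\by)(f)=\sum_{i=1}^s\big(f(x_i)-f(y_i)\big).
\end{equation*}
Given weights $\mathbf t\in(\C^*)^s$, define $\Psi_{U,\mathbf t}$ in the same way, with the $i$th term multiplied by $t_i$. In Section \ref{sec:Moments}, the upper bound will be reduced to a lower bound for the log canonical threshold, $\lct$, of such a map.

\begin{definition}
A tuple $\bw\in(\C^n)^s$ is \textbf{good for $U$} if $\lct_{(\bw,\bw)}\Psi_U\geq\dim U$.
\end{definition}

\noindent By (L2), the good tuples form a Zariski open set. We study them by Fourier analysis over $O=\C[[z]]$, where $z^{-m}$ plays the role of $\lambda$. Put $O_m=O/z^mO$ and $U_m=(z^{-m}O/O)\otimes U$. A polynomial $P$ with coefficients in $z^{-m}O/O$ defines a regular function $F_P(x)=\Res_{z=0}P(x)$ on the complex affine space $O_m^n$. For $w\in\C^n$, let $D_w=\{x\in O_m^n:x\equiv w \bmod z\}$, and define
\begin{equation*}
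a_w(P)=nm-\tfrac12\tp(D_w,F_P)\in[n,\infty].
\end{equation*}
Here $\tp$ is the top degree of exponential cohomology, recalled in Subsection \ref{subsec:Exp}. The number $a_w(P)$ is the analogue of $-\log|\int_{D_w}e^{iP}|$. It does not change when $m$ is increased, it is a constructible function of $(P,w)$, and $a_w(tP)=a_w(P)$ for $t\in\C^*$. These facts follow from (E1)--(E4). Constants $C$ in dimension estimates never depend on $m$ or on the parameters $A$, $\alpha$ and $b$ below.

Our first lemma is Plancherel's identity at the level of dimensions.

\begin{lemma}\label{lem:Plancherel}
Let $N$ be a finite-dimensional vector space, $\Theta:X\to N^*$ a morphism of varieties, and $F$ a regular function on $X$. Then
\begin{equation*}
\max_Y\big(\dim Y+\tp(X,F+\langle v,\Theta\rangle)\big)\leq\dim N+\dim(X\times_{N^*}X),
\end{equation*}
where $Y\subseteq N$ runs over irreducible subvarieties and $v$ is a general point of $Y$. Equality holds if $F=0$.
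\end{lemma}
\begin{proof}
Let $\mathcal M=\Theta_!\mathcal E^F$. Its stalk at $y$ vanishes above degree $2\dim\Theta^{-1}(y)$ and, if $F=0$ and the fiber is non-empty, is non-zero in that degree. So its top perverse degree is at most $\dim(X\times_{N^*}X)$, with equality if $F=0$. By (E5), the Fourier transform of $\mathcal M$ has the same top perverse degree, and this equals the left side minus $\dim N$.
\end{proof}

\begin{lemma}\label{lem:Criterion}
Write $a_{\bw}(P)=\sum_ia_{w_i}(P)$.
\begin{enumerate}
\item Suppose that $\lct_{(\bw,\bw)}\Psi_{U,\mathbf t}\geq\dim U$ for some $\mathbf t$. Then, for every polynomial $P_0$ with coefficients in $\C((z))/O$ and all $m$ and $A$,
\begin{equation*}
\dim\{P\in P_0+U_m:a_{\bw}(P)\leq A\}\leq2A .
\end{equation*}
\item Let $\kappa\in\R$. Suppose that $\{P\in U_m:\min(a_{\bw}(P),a_{\bw'}(P))\leq A\}$ has codimension at least $\kappa m-2A-C$ for all $m$ and $A$. Then $\lct_{(\bw,\bw')}\Psi_U\geq\kappa$.
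\end{enumerate}
In particular, the hypothesis of Item 1 implies that $\bw$ is good for $U$.
\end{lemma}
\begin{proof}
In Item 1, we may increase $m$ so that $z^mP_0=0$. Let $X=\prod D_{w_i}$, and map $X$ to $U_m^*$ by $\bx\mapsto(P\mapsto\sum t_iF_P(x_i))$. The residue pairing is perfect, so the fiber product is the set of solutions of $\Psi_{U,\mathbf t}=0$ over $O_m$ that reduce to $(\bw,\bw)$. By (L1), its dimension is at most $m(2sn-\dim U)$. By (E2) and (E4), $\tp(X,\sum t_iF_P(x_i))=2snm-2a_{\bw}(P)$. Item 1 now follows from Lemma \ref{lem:Plancherel}.

For Item 2, take all $t_i=1$ and let $X$ be the disjoint union of $\prod D_{w_i}$ and $\prod D_{w_i'}$. The equality in Lemma \ref{lem:Plancherel} bounds the dimension of the fiber product by $m(2sn-\kappa)+C$. Apply (L1).
\end{proof}

\noindent The freedom to insert weights will be essential in Sections \ref{sec:Forms} and \ref{sec:Moments}. We now construct the dilations, in two settings at once.
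\begin{itemize}
\item In the \textbf{homogeneous setting}, $U=\cH_{n,k}$ and $e=n$. A subvariety of $\C^e$ is \textbf{spanning} if it is irreducible and lies in no linear hyperplane.
\item In the \textbf{affine setting}, $U=uV_k=\{uf(x):f\in V_k\}$, a space of polynomials in $(u,x)\in\C\times\C^d$, and $e=d$. For $w\in\C^d$, we abbreviate $a_{(1,w)}$ to $a_w$; it equals $a_{(u,w)}$ for every $u\neq0$. A subvariety of $\C^e$ is \textbf{spanning} if it is irreducible and lies in no affine hyperplane. We usually omit the factor $u$ from polynomials and the coordinate $1$ from points.
\end{itemize}
Let $b\in\N^e$ be non-increasing. A \textbf{dilation of type $b$} is given, after a permutation of the variables, by functions
\begin{equation}\label{eq:Ell}
\ell_i=x_i+\sum_{j>i}g_{ij}x_j+g_{i0},
\end{equation}
where $g_{ij}\in\C[z]$ has degree less than $b_i-b_j$. The term $g_{i0}$ is zero in the homogeneous setting and has degree less than $b_i$ in the affine setting. The dilation acts on $U_m$ by the substitution $g^*:\ell^\beta\mapsto z^{b\cdot\beta}x^\beta$. Its image is
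\begin{equation*}
\cL_b=\bigoplus_\beta\big(z^{-(m-b\cdot\beta)_+}O/O\big)x^\beta .
\end{equation*}
The dilations of type $b$ depend on $h'(b)$ parameters, where $h'(b)=h(b)$ in the homogeneous setting and $h'(b)=h(b)+|b|$ in the affine setting. Finally, let $\Sigma_\alpha$ be the set of $P\in U_m$ such that $a_w(P)\leq\alpha$ at the general point $w$ of some spanning variety.

\begin{lemma}\label{lem:Descent}
Let $Y\subseteq U_m$ be a non-empty constructible set on which $\min_wa_w\leq\alpha$. Then there are a type $b$ with $|b|\leq\alpha$, a dilation $g$ of type $b$, and $P_0\in U_m$ such that
\begin{equation*}
\dim Y\leq h'(b)+\dim(\Sigma_{\alpha-|b|+e}\cap\cL_b)+\dim\big(Y\cap(P_0+\ker g^*)\big).
\end{equation*}
\end{lemma}
\begin{proof}
For irreducible $W\subseteq\C^e$, let $a_W(P)$ be the general value of $a_w(P)$ on $W$, and set $\tilde a(P)=\min_W(a_W(P)-\dim W)$. This is always non-negative, and it is at most $\alpha$ on $Y$.

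Suppose that a minimizing $W$ is not spanning. After a linear or affine change of variables over $\C$, it lies in $\{x_1=0\}$. Put $P'(x)=P(zx_1,x_2,\dots,x_e)$. For $w=(0,w')$, this substitution presents the union of the sets $D_{(y,w')}$, $y\in\C$, as the product of $D_w$ with a line. By (E2) and (E3), either $a_{(y,w')}(P')\leq a_w(P)-1$ for some $y$, or $a_{(y,w')}(P')\leq a_w(P)$ for general $y$. One of the alternatives holds for general $w\in W$. In the first case the points $(y,w')$ fill a set of dimension at least $\dim W$, and in the second a set of dimension $\dim W+1$. In both cases $\tilde a(P')\leq\tilde a(P)-1$.

After some number $j\leq\alpha$ of such steps we reach a spanning minimizer, and hence an element of $\Sigma_{\alpha-j+e}$. The composite substitution has coefficients in $O$ and determinant of order $j$. Apply Gaussian elimination to its inverse, always pivoting on an entry of largest pole order. This shows that the image of $O^e$ under the substitution is $\{x:\ell_i(x)\in z^{b_i}O\mbox{ for all }i\}$, with $\ell_i$ as in \eqref{eq:Ell} and $|b|=j$. The substitution therefore differs from a dilation $g$ by a linear or affine automorphism of $O^e$. Such an automorphism permutes the sets $D_w$ and preserves spanning varieties, so $g^*P\in\Sigma_{\alpha-|b|+e}$.

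There are finitely many types and permutations, so one choice serves for a subset of $Y$ of full dimension. Bound the dimension of the corresponding set of pairs $(g,P)$ by means of the map $(g,P)\mapsto(g,g^*P)$.
\end{proof}

\begin{lemma}\label{lem:Sigma}
Let $\mathcal G\subseteq(\C^e)^\sigma$ be a constructible set that meets $W^\sigma$ in a dense subset for every spanning $W$. Let $\cL\subseteq U_m$ be a linear subspace. Suppose that each $\bw\in\mathcal G$ is good for some $U'\subseteq U$ with $\dim(\cL\cap U'_m)\geq L$. Then
\begin{equation*}
\codim_{\cL}(\Sigma_\alpha\cap\cL)\geq L-2\sigma\alpha-e\sigma .
\end{equation*}
\end{lemma}
\begin{proof}
Each $P\in\Sigma_\alpha$ satisfies $a_{\bw}(P)\leq\sigma\alpha$ for some $\bw\in\mathcal G$. For fixed $\bw$, Lemma \ref{lem:Criterion} shows that these $P$ meet each coset of $\cL\cap U'_m$ in dimension at most $2\sigma\alpha$. The tuple $\bw$ has $e\sigma$ parameters.
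\end{proof}

\section{Good Tuples for Homogeneous Forms}\label{sec:Forms}

We work in the homogeneous setting. The kernel of a dilation of type $b$ has dimension $K(n,k)|b|$ when $m$ is large. We will show that $\dim\Sigma_\alpha$ grows more slowly than $K(n,k)\alpha$. The saving comes from cubic forms. Put $y_2=0$ and, for $n\geq3$,
\begin{equation*}
y_n=\max_{1\leq t\leq n-2}\frac1t\sum_{v=1}^tv(n-1-v)=\max_{1\leq t\leq n-2}\frac{(t+1)(3n-4-2t)}6\leq\frac{(3n-2)^2}{48}.
\end{equation*}
Define $\sigma_n=n+\lceil y_n\rceil$ and $g_n=K(n,3)-2\sigma_n$. Direct computation for $n\leq8$, and the bound $g_n>n^2/8-7/6$ for $n\geq9$, give
\begin{equation}\label{eq:Gain}
(g_2,\dots,g_7)=(2,2,3,3,4,6)\qquad\mbox{and}\qquad g_n\geq n\quad(n\geq8).
\end{equation}

For a matrix $B$ with entries in $\C((z))/O$, let $R(B)$ be the length of the $O$-module generated by its columns. By the Smith normal form, this is the largest pole order of a minor of any lift of $B$, the empty minor included. The function $R$ is constructible and does not increase on passing to a submatrix.

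\begin{lemma}\label{lem:Hessian}
Let $Y$ be the set of cubics $P=\sum_{i<j<l}c_{ijl}x_ix_jx_l$ with coefficients in $z^{-m}O/O$ such that $R(\nabla^2P(e_v))\leq\varrho$ at every standard basis vector $e_v$. Then $\dim Y\leq y_n\varrho$.
\end{lemma}
\begin{proof}
We may assume $n\geq3$. Extend $c_{ijl}$ symmetrically, and by zero when two indices coincide. The Hessian at $e_v$ is $(c_{vjl})_{j,l}$. Let $R_v(J,L)$ be the value of $R$ on its submatrix with rows $J$ and columns $L$. After partitioning $Y$, we may assume that all these numbers are constant.

Order the indices in any way, and choose the coefficients one at a time, in increasing order of the sum of the positions of their indices. Let $v,j,l$ be distinct with $j$ before $l$, and let $A$ consist of the indices before $j$ other than $v$. Consider the submatrix of the $v$th Hessian with rows $A\cup\{j\}$ and columns $A\cup\{j,l\}$. The coefficient $c_{vjl}$ occurs in it once, and all other entries have been chosen earlier. Take a minor of largest pole order in rows $A$ and columns $A\cup\{j\}$, and border it with row $j$ and column $l$. The result is an affine function of $c_{vjl}$ whose slope is that minor, up to sign. So, given the earlier coefficients, $c_{vjl}$ ranges over a set of dimension at most
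\begin{equation}\label{eq:Freedom}
R_v(A\cup\{j\},A\cup\{j,l\})-R_v(A,A\cup\{j\}).
\end{equation}

Now choose the order uniformly at random. Let $\varphi(t)$ be the average of $R_v(A,A\cup\{j\})$ over disjoint $\{v\}$, $\{j\}$ and $A$ with $|A|=t$. Put $\Delta_t=\varphi(t)-\varphi(t-1)$ for $1\leq t\leq n-2$. Then $\Delta_t\geq0$, $\sum\Delta_t\leq\varrho$, and \eqref{eq:Freedom} has mean $\Delta_{|A|+1}$. For the coefficient whose indices have positions $i<j<l$, we may let $v$ be the index in position $l$ or the one in position $i$. Therefore
\begin{equation*}
\dim Y\leq\sum_{i<j<l}\min(\Delta_i,\Delta_{j-1})=\int_0^\infty\#\{i<j<l:\Delta_i>\tau,\ \Delta_{j-1}>\tau\}\,d\tau .
\end{equation*}
If $t_1<\dots<t_r$ are the indices with $\Delta_t>\tau$, the integrand is $\sum_{v=1}^rv(n-1-t_v)\leq y_nr$. Integrating in $\tau$ gives the result.
\end{proof}

\begin{lemma}\label{lem:Cubic}
Let $n\geq2$. A tuple of $\sigma_n$ vectors in $\C^n$, any $n$ of which are independent, is good for $\cH_{n,3}$.
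\end{lemma}
\begin{proof}
Write $s=\sigma_n$ and $U=\cH_{n,3}$. The maps $\epsilon^{-1}\Psi_U(\bx+\epsilon\mathbf v,\bx)$ form a polynomial family, whose member at $\epsilon=0$ is $\Theta(\bx,\mathbf v)(f)=\sum v_i\cdot\nabla f(x_i)$. By (L2), it suffices to show that $\lct_{(\bw,0)}\Theta\geq\dim U$. Set
\begin{equation*}
\mathcal I=\Big\{(P,\bx)\in U_m\times\prod D_{w_i}:\nabla P(x_i)=0\mbox{ for all }i\Big\}.
\end{equation*}
Over $O_m$, the map $\Theta(\bx,\cdot)$ is linear, and its cokernel is dual to the fiber of $\mathcal I$ over $\bx$. So the solutions of $\Theta=0$ with $\bx\in\prod D_{w_i}$ have dimension $m(sn-\dim U)+\dim\mathcal I$. By (L1), it suffices to prove $\dim\mathcal I\leq snm$.

Restrict to a piece of $\mathcal I$ on which the numbers $\varrho_i=R(\nabla^2P(x_i))$ are constant, and relabel so that $\varrho_1\leq\dots\leq\varrho_s$. The points $x_1,\dots,x_n$ depend on at most $n^2m$ parameters and form a basis of $O_m^n$. In this basis, the equations $\nabla P(x_i)=0$ for $i\leq n$ say that $P$ contains only square-free monomials. By Lemma \ref{lem:Hessian}, $P$ then has at most $y_n\varrho_n$ parameters. For fixed $P$ and $i>n$, the scheme $\nabla P=0$ has a Zariski tangent space of dimension $nm-\varrho_i$ at $x_i$. The piece therefore has dimension at most
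\begin{equation*}
n^2m+y_n\varrho_n+(s-n)(nm-\varrho_n)\leq snm .\qedhere
\end{equation*}
\end{proof}

\noindent For $n\geq2$ and $k\geq3$, define
\begin{equation}\label{eq:SigmaNK}
\sigma(n,k)=\sigma_n+\sum_{j=4}^k\Big\lfloor\frac{K(n-1,j)}2\Big\rfloor,\qquad\mbox{so that}\qquad 2\sigma(n,k)\leq K(n,k)-g_n .
\end{equation}
Put also $\sigma(1,k)=1$.

\begin{proposition}\label{prop:Forms}
Let $n\geq1$. The following tuples are good for $\cH_{n,k}$.
\begin{enumerate}
\item For $k\geq3$, a general tuple of $\sigma(n,k)$ points on any spanning variety.
\item For $k\geq4$, a tuple of $\lfloor K(n,k)/2\rfloor$ standard basis vectors in which every basis vector occurs.
\item For $k\geq3$, the tuple of $s$ zero vectors, provided that $2s\geq K(n,k)+n-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $n=1$, Items 1 and 2 hold because $\Psi_U$ is a submersion at the points in question. For $n\geq2$, we deduce Item 1 from Item 2 in dimension $n-1$, and then Item 2 from Item 1.

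\medskip\noindent\emph{Item 1.} The case $k=3$ is Lemma \ref{lem:Cubic}. Let $k\geq4$, and let $Z\subseteq\mathbb P^{n-1}$ be the closure of the image of the spanning variety. Rescaling a vector $w_i$ amounts to inserting a weight. By Lemma \ref{lem:Criterion}, goodness thus depends only on the points $[w_i]$. Since goodness is an open condition, we need only one good tuple on $Z$.

A general hyperplane section of $Z$ spans its hyperplane \cite[Proposition 18.10]{Har92}. Choose coordinates so that $[e_1],\dots,[e_{n-1}]\in Z\cap\{x_n=0\}$. Where $x_n\neq0$, use the local coordinates $u=x_n^k$ and $\xi=(x_1,\dots,x_{n-1})/x_n$. The components of $\Psi_{U,\mathbf t}$ become
\begin{equation}\label{eq:Components}
\sum_it_i\big(u_i\xi_i^\beta-u_i'\xi_i'^{\,\beta}\big),\qquad|\beta|\leq k .
\end{equation}
Split the indices into a group $G_3$ of size $\sigma_n$ and groups $G_j$ of size $\lfloor K(n-1,j)/2\rfloor$ for $4\leq j\leq k$. Put $\omega_l=((l-3)_+)^2$. For $i\in G_j$, set
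\begin{equation*}
\xi_i=\epsilon^{-2(j-3)}\eta_i,\qquad\xi_i'=\epsilon^{-2(j-3)}\eta_i',\qquad t_i=\epsilon^{2j(j-3)-\omega_j},
\end{equation*}
and multiply the components \eqref{eq:Components} with $|\beta|=l$ by $\epsilon^{\omega_l}$. The group $G_j$ then enters these components with the exponent $\omega_l-\omega_j-2(j-3)(l-j)$ on $\epsilon$. For $l\geq3$, this is $(l-j)^2$. For $l<3$, it is $(j-3)^2+2(j-3)(3-l)$. So we have a polynomial family in $\epsilon$. At $\epsilon=0$, the group $G_3$ appears exactly in the components with $|\beta|\leq3$, and $G_j$, for $j\geq4$, exactly in those with $|\beta|=j$.

The limit is thus a collection of maps in disjoint sets of variables. The map belonging to $G_3$ is $\Psi_{\cH_{n,3}}$, written in the coordinates above with $3$ in place of $k$. The map belonging to $G_j$ is $\Psi_{\cH_{n-1,j}}$ in the variables $u^{1/j}\eta$. Consider the diagonal point at which all $u_i=1$, the points of $G_3$ are general points of $Z$, and the $\eta_i$ with $i\in G_j$, $j\geq4$, form a tuple as in Item 2. By Lemma \ref{lem:Cubic}, the induction hypothesis and (L3), the limit has threshold at least $\dim U$ there.

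Finally, for $v<n$, the function $x_n/x_v$ is non-constant on $Z$ and vanishes at $[e_v]$, so it takes every small value near $[e_v]$. Hence, for small $\epsilon\neq0$, there are points of $Z$ whose rescaled coordinates $\eta_i$ are as close as we like to the chosen ones. By (L2), $\Psi_{U,\mathbf t}$ has threshold at least $\dim U$ at the resulting tuple. This tuple is good by Lemma \ref{lem:Criterion}.

Lemma \ref{lem:Sigma} now gives
\begin{equation}\label{eq:SigmaBound}
\dim\Sigma_\alpha\leq2\sigma(n,k)\alpha+C .
\end{equation}

\medskip\noindent\emph{Item 2.} Write $K=K(n,k)$, $s=\lfloor K/2\rfloor$ and $r=\lfloor(n+2)/4\rfloor$. By \eqref{eq:Gain}, $g_n\geq2r$, and so $\sigma(n,k)\leq s-r$. Let $Y\subseteq U_m$ be a constructible set on which each $a_{e_i}$ has a constant finite value $a_i$, and let $\alpha=\min a_i$. We may increase $m$ so that $m\geq k\alpha$. Apply Lemma \ref{lem:Descent}, number the variables as in \eqref{eq:Ell}, and put $N=\ker g^*$. As an $O$-module, $N$ is generated by the elements $z^{-b\cdot\beta}\ell^\beta$, and $\dim N=K|b|$.

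Let $X=\prod_{i\leq r}D_{e_i}$ and $\bx\in X$. We claim that the image of $N$ under $P\mapsto(\nabla P(x_i))_{i\leq r}$ has length at least
\begin{equation*}
L=\sum_{i\leq r}\sum_{j\leq n}\big((k-1)b_i+b_j\big)=(k-1)n\sum_{i\leq r}b_i+r|b| .
\end{equation*}
It suffices to show that the gradients of the $rn$ forms $\ell_i^{k-1}\ell_j$ give a basis of $O^{rn}$, and this may be checked modulo $z$. We have $\ell_i(e_{i'})=0$ for $i'<i$ and $\ell_i(e_i)=1$. So the matrix is block triangular, and its $i$th diagonal block is the invertible map $\ell\mapsto\ell+(k-1)\ell(e_i)\ell_i$ on linear forms. This proves the claim.

By the claim, the fibers of the map $X\to N^*$, $\bx\mapsto(P\mapsto\sum F_P(x_i))$, have Zariski tangent spaces of dimension at most $rnm-L$. The fiber product thus has dimension at most $2rnm-L$. Lemma \ref{lem:Plancherel}, with $F=\sum F_{P_0}(x_i)$, gives
\begin{equation*}
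\dim\big(Y\cap(P_0+N)\big)\leq2\sum_{i\leq r}a_i+K|b|-L .
\end{equation*}
Combining this with Lemma \ref{lem:Descent} and \eqref{eq:SigmaBound}, and using $K\leq2s+1$ and $k\geq4$, we find
\begin{equation*}
\dim Y\leq2\sum_{i\leq r}a_i+2(s-r)\alpha+\Big[h(b)+(r+1)|b|-3n\sum_{i\leq r}b_i\Big]+C .
\end{equation*}
The bracket is linear in $b$. To see that it is non-positive, it is enough to consider $b=(1,\dots,1,0,\dots,0)$ with $c$ ones, where it equals $c(n-c+r+1)-3n\min(c,r)$. For $c\leq r$, this is non-positive because $r\leq n$. For $c\geq r$, it is at most $(n+r+1)^2/4-3nr$. This last expression is convex in $n$ and negative at both ends of the range $4r-2\leq n\leq4r+1$. Therefore $\dim Y\leq2a_{\bw}+C$, and Lemma \ref{lem:Criterion} applies.

\medskip\noindent\emph{Item 3.} The bound \eqref{eq:SigmaBound} holds for all $n\geq1$, and $2\sigma(n,k)\leq K(n,k)$. Since $h(b)\leq(n-1)|b|$, Lemma \ref{lem:Descent} shows that $\{P:a_0(P)\leq\alpha\}$ has dimension at most
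\begin{equation*}
(n-1)|b|+K(n,k)(\alpha-|b|)+K(n,k)|b|+C\leq2s\alpha+C .
\end{equation*}
Apply Lemma \ref{lem:Criterion} once more.
\end{proof}

\section{Moment Estimates}\label{sec:Moments}

We now work in the affine setting with $U=uV_q$, where $q$ is sufficiently large. Proposition \ref{prop:Forms} will handle degrees $k\geq3$. Degree two needs a separate argument.

\begin{lemma}\label{lem:Frame}
Let $w_0,\dots,w_d\in\C^d$. Suppose that, for $1\leq l\leq d$, there is a linear combination $\tilde x_l$ of $1,x_l,\dots,x_d$ that vanishes at $w_0,w_{l+1},\dots,w_d$, equals $1$ at $w_l$, and is different from $1/2$ at $w_1,\dots,w_{l-1}$. Then $(w_0,\dots,w_d)$ is good for $uV'$, where $V'$ is spanned by $V_2$ and the cubics $\tilde x_i\tilde x_l^2$ with $i\leq l$. The hypothesis holds for general points of any spanning variety.
\end{lemma}
\begin{proof}
For the last statement, note that $\tilde x_l$ is determined by the general points $w_0,w_l,\dots,w_d$ and is non-constant on the variety.

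The map $\Psi_{uV'}$ is a submersion at the diagonal point provided that no non-zero $f\in V'$ vanishes together with its gradient at all the $w_a$. Let $f$ vanish in this way. By induction on $d$, the case $d=0$ being trivial, $f$ vanishes on the hyperplane $\tilde x_1=0$. So $f=\tilde x_1f_1$, where $f_1$ is an affine function plus $\sum c_l\tilde x_l^2$. Since $f_1$ and its gradient vanish at $w_1$, we have $f_1=\sum c_l(\tilde x_l-\tilde x_l(w_1))^2$. Also, $f_1$ vanishes at $w_0,w_2,\dots,w_d$. For $a\geq2$, this gives
\begin{equation*}
0=f_1(w_a)-f_1(w_0)=\sum_{l\geq a}c_l\,\tilde x_l(w_a)\big(\tilde x_l(w_a)-2\tilde x_l(w_1)\big).
\end{equation*}
This system is triangular with diagonal entries $1-2\tilde x_a(w_1)\neq0$. Thus $c_2=\dots=c_d=0$, and then $f_1(w_0)=0$ gives $c_1=0$.
\end{proof}

\begin{lemma}\label{lem:Optimize}
Let $p\geq2d+2$. For all $m$, all $\alpha\geq0$ and all types $b$,
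\begin{equation*}
\codim_{\cL_b}(\Sigma_\alpha\cap\cL_b)\geq m(\Lambda(p)+1)-(p-1)|b|+h(b)-p\alpha-C .
\end{equation*}
\end{lemma}
\begin{proof}
Denote the codimension by $\Gamma$. Since $p_{2,1}=2d+2$, Lemma \ref{lem:Lambda} reduces us to $p=p_{k,c}$, where either $k\geq3$ or $(k,c)=(2,1)$. In this case $p-p_{k,i}=2(i-c)$. We first show that
\begin{equation}\label{eq:Step1}
\Gamma\geq\sum_{|\beta|\leq k}(m-b\cdot\beta)_++\sum_{i>c}2(i-c)\Big(\frac m{k+1}-b_i\Big)-p\alpha-C .
\end{equation}

Let $(k,c)=(2,1)$. In the notation of Lemma \ref{lem:Frame}, $\cL_b$ contains $z^{-(m-b\cdot\beta)_+}\tilde x^\beta$, because $b$ is non-increasing. Lemma \ref{lem:Sigma} with $\sigma=d+1$ gives
\begin{equation*}
\Gamma\geq\sum_{|\beta|\leq2}(m-b\cdot\beta)_++\sum_{i\leq l}(m-b_i-2b_l)_+-p\alpha-C .
\end{equation*}
Now \eqref{eq:Step1} follows from Lemma \ref{lem:Elementary}, applied in degree $3$ to the numbers $m/3-b_i$ in reverse order.

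Let $k\geq3$ and $n=d+1$. For $0\leq r\leq d-c$, let $V^{(r)}$ be the sum of $V_k$ and the forms of degree $k+1$ in the last $r$ variables. Put $\tau_0=0$ and $\tau_r=\lceil(K(r,k+1)+r-1)/2\rceil$. We claim that a general tuple of $\sigma(n,k)+\tau_r$ points on a spanning variety is good for $uV^{(r)}$. For $r=0$, this is Item 1 of Proposition \ref{prop:Forms} in the coordinates \eqref{eq:Components}. For $r\geq1$, give the last $\tau_r$ pairs the weight $\epsilon^{2k+1}$, write their positions as $\epsilon^{-2}\eta$, and multiply the components of degree $k+1$ by $\epsilon$. At $\epsilon=0$, the map splits into $\Psi_{uV_k}$ and $\Psi_{\cH_{r,k+1}}$, the latter in the last $r$ of the variables $u^{1/(k+1)}\eta$. Fixed points of the variety have $\eta\to0$. The claim follows from Item 3 of Proposition \ref{prop:Forms}, (L2), (L3) and Lemma \ref{lem:Criterion}.

Apply Lemma \ref{lem:Sigma}, and drop the positive parts in degree $k+1$. We obtain
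\begin{equation}\label{eq:EachR}
\Gamma\geq\sum_{|\beta|\leq k}(m-b\cdot\beta)_++K(r,k+1)\sum_{i>d-r}\Big(\frac m{k+1}-b_i\Big)-2\big(\sigma(n,k)+\tau_r\big)\alpha-C .
\end{equation}
For $1\leq r\leq d-c$, give this inequality the weight $\theta_r=2/K(r,k+1)$, and give the remaining weight to $r=0$. This is a convex combination, because $\sum_{r\geq1}2/\binom{r+3}3=1$. The result is \eqref{eq:Step1}, with $p$ replaced by
\begin{equation*}
2\sigma(n,k)+2(d-c)+\zeta,\qquad\mbox{where}\qquad\zeta=\sum_{r=1}^{d-c}\theta_r\big(2\tau_r-K(r,k+1)\big).
\end{equation*}
By \eqref{eq:SigmaNK}, this number is at most $p_{k,c}$ as soon as $\zeta\leq g_n-n+3$. Since $2\tau_r-K(r,k+1)\leq r$ and $d-c\leq n-2$,
\begin{equation*}
\zeta\leq\sum_{r=1}^{n-2}\frac{2r}{\binom{r+3}3}=\frac{3(n-1)(n-2)}{n(n+1)} .
\end{equation*}
By \eqref{eq:Gain}, this suffices unless $n\in\{5,6\}$, where we need $\zeta\leq1$. If $k=3$, the term $r=1$ vanishes, and $\zeta\leq\frac25+\frac3{10}+\frac8{35}<1$. If $k\geq4$, then $\zeta\leq\frac25+\frac4{15}+\frac6{35}+\frac4{35}<1$. This proves \eqref{eq:Step1}.

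Next, the identity $t_+=t+(-t)_+$ gives
\begin{equation*}
(p-1)|b|-h(b)+\sum_{|\beta|\leq k}(m-b\cdot\beta)_+=m\dim V_k+\sum_i2(i-c)b_i+\sum_{|\beta|\leq k}(b\cdot\beta-m)_+ .
\end{equation*}
The last sum is at least $\sum_{i\leq c}2(c-i)(b_i-m/k)$. This is trivial for $c=1$. Otherwise, keep only the exponents of $x_i^{k-1}x_l$ with $i\leq l\leq c$, and apply Lemma \ref{lem:Elementary} to the numbers $b_i-m/k$. When we insert this in \eqref{eq:Step1}, the terms in $b$ on the right cancel, leaving
\begin{equation*}
\Gamma+(p-1)|b|-h(b)+p\alpha+C\geq m\Big(\dim V_k+\sum_{i\leq c}\frac{2(i-c)}k+\sum_{i>c}\frac{2(i-c)}{k+1}\Big).
\end{equation*}
By \eqref{eq:Lambda} and Lemma \ref{lem:Lambda}, the right side is $m(\Lambda(p)+1)$.
\end{proof}

\begin{proposition}\label{prop:Threshold}
Let $s\geq d+1$. The map $\Psi_{uV_q}$, formed with $s$ pairs, has threshold at least $\Lambda(2s)+1$ at every point whose $u$-coordinates are all non-zero.
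\end{proposition}
\begin{proof}
Let $Y$ be the set in Item 2 of Lemma \ref{lem:Criterion}. On it, $\min_wa_w\leq\alpha=A/s$. Lemmas \ref{lem:Descent} and \ref{lem:Optimize}, with $p=2s$, give
\begin{equation*}
\codim Y\geq\codim_{\cL_b}(\Sigma_{\alpha-|b|+d}\cap\cL_b)-h(b)-|b|\geq m(\Lambda(2s)+1)-2A-C .\qedhere
\end{equation*}
\end{proof}

\noindent We return to the real numbers and remove the radial variable $u$. Fix a cube $B\subseteq\R^d$ and a function $\vartheta\in C_c^\infty((1/2,2))$ with $\vartheta(1)=1$. For a real polynomial $P$ of degree at most $q$ with $P(0)=0$, let $|P|$ be the norm of its coefficient vector, and put
\begin{equation*}
I(P)=\int_Be^{iP(x)}dx\qquad\mbox{and}\qquad J(P,t)=\int_\R\int_Be^{iu(P(x)-t)}\vartheta(u)\,dx\,du .
\end{equation*}

\begin{lemma}\label{lem:Radial}
For all $\delta>0$ and $M_0>0$, there is a constant $C$ such that, whenever $\lambda\geq1$ and $|P|\leq\lambda$,
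\begin{equation*}
|I(P)|^{2s}\leq C\lambda^\delta\int_{|t|\leq C\lambda}|J(P,t)|^{2s}dt+C\lambda^{-M_0}.
\end{equation*}
\end{lemma}
\begin{proof}
By Fourier inversion, $2\pi I(P)=\int J(P,t)e^{it}dt$. Let $G(v)$ be the volume of $\{x\in B:P(x)\leq v\}$. Integration by parts gives $J(P,t)=\int\kappa(v-t)G(v)\,dv$, where $\kappa(v)=-\int iu\vartheta(u)e^{iuv}du$. This is a Schwartz function all of whose moments vanish.

Fix an integer $M$ and a number $L\geq1$. Let $\mathcal X$ be the set of $v$ near which $G$ is not $C^M$, or at which $|G^{(M)}(v)|>L^{-M}$. As a function of $(P,v)$, $G$ is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{CLR00}. By smooth cell decomposition \cite{vdD98}, $\mathcal X$ is a union of a bounded number of points and of open intervals on which $G$ is $C^M$, uniformly in $P$ and $L$. Each interval has length $O(L)$. Indeed, an $M$th finite difference of $G$ with step $l$ inside it is bounded, and it is at least $(l/L)^M$ in absolute value. So the $L$-neighborhood $\mathcal X'$ of $\mathcal X$ has measure $O(L)$.

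For $t\notin\mathcal X'$, let $T$ be the Taylor polynomial of $G$ at $t$ of degree $M-1$. Then $|G(v)-T(v)|\leq(|v-t|/L)^M$ for $|v-t|<L$. In particular, $T$ is bounded on this interval, and so the same estimate holds for all $v$, up to a constant. Since $\kappa$ annihilates $T$, we get $|J(P,t)|\leq CL^{-M}$. Finally, $J(P,t)=O(|t|^{-M-1})$ for $|t|\geq C\lambda$. By H\"older's inequality on $\mathcal X'$,
\begin{equation*}
|I(P)|\leq CL\Big(\int_{|t|\leq C\lambda}|J(P,t)|^{2s}dt\Big)^{1/2s}+C\lambda L^{-M}+C\lambda^{-M}.
\end{equation*}
Take $L=\lambda^{\delta/2s}$ and $M$ large.
\end{proof}

\begin{proposition}\label{prop:Volume}
Let $s\geq2$ and let $q$ be sufficiently large. Let $v_d(\epsilon)$ be the volume of $\{(\bx,\by)\in B^{2s}:|\Psi_{V_q}(\bx,\by)|\leq\epsilon\}$. For each $\delta>0$, we have $v_d(\epsilon)\leq C\epsilon^{sd-\nu_s(d)-\delta}$ for $0<\epsilon\leq1$.
\end{proposition}
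\begin{proof}
First let $s\geq d+1$. Put $\lambda=1/\epsilon$ and $N=\dim V_q-1$. The indicator of a ball is majorized by a non-negative integrable function whose Fourier transform has compact support. Using such a majorant for the values of $\Psi_{V_q}$, and then another for $(P,t)$, we get
\begin{equation*}
v_d(\epsilon)\leq C\lambda^{-N}\int_{|P|\leq C\lambda}|I(P)|^{2s}dP\qquad\mbox{and}\qquad\int_{|P|,|t|\leq C\lambda}|J(P,t)|^{2s}dP\,dt\leq C'\lambda^{N+1}\tilde v(C'\epsilon).
\end{equation*}
Here $\tilde v(\epsilon)$ is the volume of the subset of $([1/2,2]\times B)^{2s}$ on which $|\Psi_{uV_q}|\leq\epsilon$. By Proposition \ref{prop:Threshold} and (L4), $\tilde v(\epsilon)\leq C\epsilon^{\Lambda(2s)+1-\delta}$. Lemma \ref{lem:Radial} then gives $v_d(\epsilon)\leq C\epsilon^{\Lambda(2s)-2\delta}$, as required.

Now let $d>e=s-1$. By \eqref{eq:Nu}, $\nu_s(d)=\nu_s(e)=(s-1)(s-2)/6$. So it suffices to prove
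\begin{equation}\label{eq:Reduce}
v_d(\epsilon)\leq C\epsilon^{s(d-e)}v_e(C\epsilon),
\end{equation}
where $v_e$ is defined with a sufficiently large cube. Regard $\bx$ and $\by$ as $s\times d$ matrices. Let $X$ and $Y$ be the $e\times d$ matrices of their components in an orthonormal basis of $(1,\dots,1)^\perp\subseteq\R^s$. The conditions of degree one and two imply that the means of $\bx$ and $\by$ differ by $O(\epsilon)$, and that $X^TX-Y^TY=O(\epsilon)$.

Let $\Pi$ be the row space of $X$. In orthonormal coordinates adapted to $\Pi$, write $X=(X_1,0)$ and $Y=(Y_1,Y_2)$. The linear Blaschke--Petkantschin formula reads $dX=C|\det X_1|^{d-e}dX_1\,d\Pi$. Put $\Delta=\det(Y_1^TY_1+\epsilon I)^{1/2}$. Since $X_1^TX_1=Y_1^TY_1+O(\epsilon)$, we have $|\det X_1|\leq C\Delta$. Each of the $d-e$ columns $y$ of $Y_2$ satisfies $|y|^2=O(\epsilon)$ and $Y_1^Ty=O(\epsilon)$, and so lies in a set of volume $O(\epsilon^e/\Delta)$. The components of the two means in $\Pi^\perp$ range over a set of volume $O(\epsilon^{d-e})$. The remaining variables are the projections of the $2s$ points to $\Pi$, and these satisfy the conditions defining $v_e(C\epsilon)$. Multiplying the bounds gives \eqref{eq:Reduce}.
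\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:Main}]
Let the cube $B$ contain the support of $\chi$. For $(\bx,\by)\in B^{2s}$, put $f(\xi)=\sum_j(e^{i\xi\cdot x_j}-e^{i\xi\cdot y_j})$. The variance of $\sum_j(S(x_j)-S(y_j))$ is $\int|f|^2d\rho$, and so
\begin{equation}\label{eq:Gauss}
\E|\psi_\lambda|^{2s}\leq C\lambda^{sd}\int_{B^{2s}}\exp\Big(-\frac{\lambda^2}2\int|f|^2d\rho\Big)\,d\bx\,d\by .
\end{equation}
Take $q\geq2s$ large and write $\Psi=\Psi_{V_q}(\bx,\by)$. We claim that $|\Psi|^2\leq C\int|f|^2d\rho$. For a complex unit vector $\xi$, the numbers $m_l=\sum_j((\xi\cdot x_j)^l-(\xi\cdot y_j)^l)$ satisfy a monic linear recurrence of order $2s$ with bounded coefficients. Hence $|m_l|\leq C^{l+1}|\Psi|$ for all $l$. The entire functions $f/|\Psi|$, for $\Psi\neq0$, therefore form a normal family. Their Taylor coefficients of order at most $q$ are fixed non-zero multiples of the components of $\Psi/|\Psi|$, so no limit of them is zero. A non-zero entire function cannot vanish on the support of $\rho$, and the claim follows from Fatou's lemma.

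The integrand in \eqref{eq:Gauss} is thus at most $\exp(-\lambda^2|\Psi|^2/C)$. Decompose $B^{2s}$ dyadically according to the size of $\lambda|\Psi|$ and apply Proposition \ref{prop:Volume}. This gives $\E|\psi_\lambda|^{2s}\leq C\lambda^{\nu_s(d)+\delta}$.
\end{proof}

\section{Examples}\label{sec:Examples}

\begin{example}[The details for Example \ref{ex:Table} when $d=2$]
The numbers $p_{k,i}$ are
\begin{equation*}
4,\ 6;\quad10,\ 12;\quad20,\ 22;\quad35,\ 37;\quad\dots
\end{equation*}
In Arnold's notation \cite{AGV88}, the successive winners \eqref{eq:Germs} are the fold $A_2$ for $2\leq s\leq3$, the umbilic $D_4$ for $3\leq s\leq5$, $E_6$ for $5\leq s\leq6$, $X_9$ for $6\leq s\leq10$, and $W_{12}$ for $10\leq s\leq11$. For $11\leq s\leq17$, the winner is $x_1^5+x_2^5$, and $\nu_s(2)=(6s-28)/5$. This germ is neither simple nor unimodal.
\end{example}

\begin{example}
If $d\geq s-1$, only the terms with $k=2$ contribute to \eqref{eq:Nu}, and $\nu_s(d)=(s-1)(s-2)/6$. Thus a fixed moment eventually stops depending on the dimension. It is then governed by a critical point of corank $s-1$ with a non-degenerate cubic part.
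\end{example}

\section{Discussion and Future Directions}\label{sec:Discussion}

Theorem \ref{thm:Main} determines the exponent of each moment, but it leaves a gap of $\lambda^\delta$ between the two bounds. When $2s$ is one of the numbers $p_{k,c}$, two germs tie, and we expect a logarithmic factor. It is natural to ask for the exact power of $\log\lambda$ and for the leading constant. In dimension one, the constants were studied in \cite{Han82}.

A second question concerns moments of non-integer order. The proof in Section \ref{sec:Attractors} applies to every real $s\geq2$. H\"older's inequality supplies a matching upper bound on each interval between consecutive integers on which \eqref{eq:Nu} is affine. What remains are the intervals whose interior contains a number $p_{k,c}/2$ with $p_{k,c}$ odd. We expect \eqref{eq:Nu} to hold there too, but our passage from formal to real integrals uses even powers.

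\appendix
\section{Appendix}

\subsection{Log Canonical Thresholds}

Let $\Theta:\C^M\to\C^N$ be a polynomial map. Its log canonical threshold $\lct_x\Theta$ is the supremum of the $\kappa$ for which $|\Theta|^{-2\kappa}$ is integrable near $x$. It is $\infty$ if $\Theta(x)\neq0$. We use the following facts \cite{Mus02,DK01}.
\begin{enumerate}[(L1)]
\item Let $\mathcal J_m$ be the set of solutions of $\Theta=0$ in $O_m^M$ that are congruent to $x$ modulo $z$. Then
\begin{equation*}
\sup_m\frac{\dim\mathcal J_m}m=\limsup_{m\to\infty}\frac{\dim\mathcal J_m}m=M-\lct_x\Theta .
\end{equation*}
\item If $\Theta_\epsilon$ depends polynomially on $\epsilon$, then $\{(\epsilon,x):\lct_x\Theta_\epsilon\geq\kappa\}$ is Zariski open.
\item The threshold is unchanged by local analytic changes of variables. If $\Theta_1$ and $\Theta_2$ involve disjoint sets of variables, the threshold of $(\Theta_1,\Theta_2)$ is the sum of their thresholds.
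\item Let $\Theta$ have real coefficients and threshold at least $\kappa$ at every point of a compact set $B\subseteq\R^M$. Then $\{x\in B:|\Theta(x)|\leq\epsilon\}$ has volume $O(\epsilon^{\kappa-\delta})$ as $\epsilon\to0$, for each $\delta>0$.
\end{enumerate}
For (L4), take a log resolution defined over $\R$. If $\Theta$ and the Jacobian vanish to orders $N_j$ and $k_j$ along a divisor whose image meets $B$, then $k_j+1\geq\kappa N_j$. These inequalities also make $|\Theta|^{-\kappa+\delta}$ integrable over $B$.

\subsection{Exponential Cohomology}\label{subsec:Exp}

For a regular function $F$ on a complex variety $X$, let $\mathcal E^F$ be the pullback under $F$ of the exponential connection on the affine line. Let $H_c^*(X,F)$ be its cohomology with compact supports, defined through the operations on holonomic algebraic $\mathcal D$-modules. We normalize degrees so that $H_c^*(X,0)=H_c^*(X,\C)$. Let $\tp(X,F)$ be the largest degree in which this cohomology is non-zero, or $-\infty$ if it vanishes. The following facts are standard; see \cite[Chapter 3]{HTT08}, \cite[Section 7]{KL85} and \cite[Chapters 2 and 12]{Kat90}.
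\begin{enumerate}[(E1)]
\item We have $\tp(X,F)\leq2\dim X$, with equality if $F=0$.
\item (K\"unneth) We have $\tp(X\times X',F+F')=\tp(X,F)+\tp(X',F')$.
\item (Base change and Leray) For a morphism $X\to T$, the function $t\mapsto\tp(X_t,F)$ is constructible. Moreover, $\tp(X,F)\leq\max_W(2\dim W+\tp(X_t,F))$, where $W\subseteq T$ is irreducible and $t\in W$ is general.
\item We have $\tp(X,tF)=\tp(X,F)$ for $t\in\C^*$. Indeed, $F_!\mathcal E^0$ is regular holonomic, so its Fourier transform has no singularities on $\C^*$.
\item The top perverse degree of a holonomic complex is the maximum of $\dim W+i$, over irreducible $W$ and integers $i$ such that the $i$th cohomology of the stalk at a general point of $W$ is non-zero. On a vector space, this degree is preserved by the Fourier transform, which is an exact equivalence on holonomic modules. For $\Theta:X\to N^*$, the $i$th cohomology of the stalk at $v\in N$ of the Fourier transform of $\Theta_!\mathcal E^F$ is $H_c^{i+\dim N}(X,F+\langle v,\Theta\rangle)$.
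\end{enumerate}

\subsection{An Inequality}

\begin{lemma}\label{lem:Elementary}
If $k\geq3$ and $\epsilon_1\geq\dots\geq\epsilon_c$ are real numbers, then
\begin{equation*}
\sum_{i\leq l}\big((k-1)\epsilon_i+\epsilon_l\big)_+\geq\sum_i2(c-i)\epsilon_i .
\end{equation*}
\end{lemma}
\begin{proof}
Put $\kappa=2/(k-1)\leq1$, and multiply the terms with $i<l$ by $\kappa$. The left side minus the right side is then at least
\begin{equation*}
k\sum_i(\epsilon_i)_++\sum_{i<l}\max(\kappa\epsilon_l,-2\epsilon_i).
\end{equation*}
For $t>0$, let $A=\#\{i:2\epsilon_i>t\}$ and $B=\#\{i:-\kappa\epsilon_i>t\}$. Separating the pairs according to their signs, we see that this expression is the integral over $t>0$ of
\begin{equation*}
\frac k2A+\frac\kappa2\binom A2+\frac2\kappa\binom B2-AB=\frac1\kappa\Big(v^2-v+\Big(1-\frac{\kappa^2}4\Big)A\Big),\qquad v=B-\frac{\kappa A}2 .
\end{equation*}
If $A=0$, then $v$ is an integer and the integrand is non-negative. If $A\geq1$, the quantity in parentheses is at least $-\frac14+\frac34>0$.
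\end{proof}

\end{document}
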